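\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\CO}{\mathcal O}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Density of states for periodic metrics]
{The integrated density of states of periodic elliptic operators with variable leading coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a periodic elliptic operator of second order in the plane whose metric is close to a flat one, two terms describe the density of states up to $O(\lambda^{-\infty})$. The same holds whenever the torus has a smoothly linearisable foliation by geodesics, and generically some geodesic foliation is necessary. In every dimension $d\ge3$ there are periodic metrics arbitrarily close to a flat one for which the remainder in Weyl's law is as large as on the round sphere.
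\end{abstract}

\maketitle

\section{Introduction}

Consider the operator
\begin{equation}\label{H}
H=(\nabla-iA)^*(\nabla-iA)+V
\end{equation}
in $L^2(\R^d,\vol_g)$, $d\ge2$. The Riemannian metric $g$, the real one-form $A$ and the real function $V$ are $C^\infty$ and invariant under a lattice $\Gamma$ with fundamental domain $\CO$. Up to conjugation by a positive function, \eqref{H} is the general self-adjoint scalar elliptic operator of second order with smooth periodic coefficients. We write $e(\lambda;x)$ for the diagonal value of the kernel of $\mathbf 1_{(-\infty,\lambda]}(H)$. The integrated density of states is
\[
N(\lambda)=\frac1{|\CO|}\int_\CO e(\lambda;x)\,d\vol_g(x).
\]
H\"ormander's local Weyl law \cite{Hor} gives
\begin{equation}\label{weyl}
N(\lambda)=c_0\lambda^{d/2}+O(\lambda^{(d-1)/2}),\qquad\lambda\to\infty.
\end{equation}
We ask for which operators this can be continued to a complete expansion
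\begin{equation}\label{complete}
N(\lambda)\sim\sum_{j=0}^\infty c_j\lambda^{d/2-j}.
\end{equation}

For $H=-\Delta+V$, the expansion was obtained by Shenk and Shubin \cite{ShSh} on the line, and by Parnovski and Shterenberg in the plane \cite{PS09} and then in all dimensions \cite{PS12}. Its pointwise version is in \cite{PS16}. Magnetic and pseudo-differential perturbations of lower order are treated in \cite{MPS}, and semiclassical perturbations whose size is a positive power of $h$ in \cite{Ivr}. On the line periodicity is not needed at all \cite{GPS}; the authors of that paper have also announced positive and negative results for non-periodic potentials when $d\ge2$. In all these works the principal symbol has constant coefficients. The methods, whether based on resonance zones or on gauge transforms, compare $H$ with a constant coefficient operator and need the difference to have lower order. A change of the metric, however small, is outside their scope, and it can make part of the geodesic flow chaotic. As far as we know, \eqref{complete} has not been established for any periodic metric with non-integrable geodesic flow.

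We show that for variable metrics the plane and higher dimensions behave in opposite ways. Let $d=2$, and let $g$ be close to a flat metric. Then for arbitrary $A$ and $V$, and for every $M$,
\begin{equation}\label{ids}
N(\lambda)=\frac1{4\pi|\CO|}\int_\CO(\lambda-V)\,d\vol_g+O(\lambda^{-M}).
\end{equation}
There is a pointwise formula of the same precision. Smallness is not the real hypothesis: it is enough that in suitable periodic coordinates one family of parallel lines consists of geodesics. Conversely, for an open and dense set of planar metrics, \eqref{ids} with $A=0$ and remainder merely $o(1)$ forces the torus $\R^2/\Gamma$ to be foliated by geodesics.

If $d\ge3$, then every $C^\infty$-neighbourhood of a flat metric contains a periodic metric such that, for $A=0$ and every $V$,
\begin{equation}\label{jump}
\limsup_{\lambda\to\infty}\frac{N(\lambda+1)-N(\lambda)}{\lambda^{(d-1)/2}}>0.
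\end{equation}
Thus the remainder in \eqref{weyl} cannot be improved, and even the second term of \eqref{complete} does not exist. In short, the theorem of \cite{PS09} survives every small perturbation of the leading coefficients, and its counterpart for $d\ge3$ does not.

\begin{remark}
Two questions remain open. In the plane we say nothing about metrics that have geodesic foliations, none of which is smoothly equivalent to a linear one. For $d\ge3$ we show that \eqref{complete} fails on an open set of metrics accumulating at every flat metric, but not that it fails generically.
\end{remark}

Let us describe the proofs. We do not approximate Floquet eigenvalues. Formula \eqref{ids} follows once we know that a wave of frequency $\rho$ does not come back to its source before time $\rho^M$. This is far longer than the logarithmic time for which rays describe waves in a chaotic flow, so we use two exact identities instead.

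The first one says that a wave cannot cross an invariant torus of KAM type. In coordinates adapted to the torus we construct an operator $P$ which is microlocally $H^M$ on one side, is zero on the other side, and has a \emph{bounded} commutator with $H$. The idea that KAM tori on a surface give almost invariant subspaces is due to Shnirelman \cite{Shn}. Our construction is algebraic and borrows the device by which Lax pairs are produced in \cite{GD}. Two tori confine the momentum to a sector of opening less than $\pi$. The second identity is a positive commutator formula in the spirit of \cite{Mou}. It shows that a wave confined to such a sector moves in one direction only, whatever the dynamics inside the sector may be.

For $d\ge3$ invariant tori no longer divide the energy surface, and the velocity can drift; this is Arnold diffusion \cite{Arn,KL}. To obtain \eqref{jump} we need much more than a drifting orbit, namely an open set of geodesics that close up in $\R^d$. We construct it explicitly. Rays are trapped in a horizontal layer, where they pass through small regions in which the metric is twisted, and each passage rotates them by a fixed small angle.

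Section 2 collects the results we quote. In Section 3 we state the theorems and reduce \eqref{ids} to a propagation estimate, which is proved in Sections 4--6. Section 7 describes the effect of closed geodesics on $N(\lambda)$. Section 8 proves the converse statement in the plane, and Section 9 contains the construction for $d\ge3$.

\section{Notation and basic facts}

Metrics are smooth and periodic, and the space of metrics has the $C^\infty$ topology. A flat metric is one with constant coefficients. We put $p(x,\xi)=|\xi|_g^2$, $D_j=-i\partial_j$ and $\hat\varphi(t)=\int e^{-its}\varphi(s)\,ds$. The notation $f_1\ll f_2$ means $f_1=O(f_2)$. None of our statements is affected by adding a constant to $V$, so we assume $H\ge1$ and put $Q=\sqrt H$. By finite speed of propagation, on a bounded time interval the kernel of $\cos tQ$ agrees locally with the corresponding kernel on $\R^d/L\Gamma$ for large $L$.

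We write $\Op(a)$ for the semiclassical quantisation, with parameter $h$, of a symbol all of whose derivatives are bounded. We use freely the composition formula, the functional calculus for $h^2H$, G\aa rding's inequality, and Egorov's theorem on bounded time intervals for
\[
U(t)=e^{-ithH};
\]
see \cite{Zw}. For symbols with bounded support in $\xi$, the $O(h^\infty)$ remainders of the calculus are $O(h^\infty)$ between any two Sobolev spaces, and the calculus is invariant under diffeomorphisms with periodic differential.

\begin{theorem}[\cite{Hor,DG,Gil}]\label{short}
Let $d=2$. Put $\mu_x(s)=e(s^2;x)$ for $s\ge0$ and $\mu_x(s)=0$ for $s<0$. Let $\hat\varphi$ be smooth, even, equal to $1$ near $0$, and supported in a small enough interval. Then, uniformly in $x$, the function $\varphi*d\mu_x(\rho)$ decays rapidly as $\rho\to-\infty$ and has a complete expansion in the powers $\rho^{1-j}$, $j\ge0$, as $\rho\to+\infty$. The heat kernel on the diagonal has a complete expansion in integer powers of $t$, beginning with $(4\pi t)^{-1}(1+(K/3-V)t)$, where $K$ is the Gaussian curvature.
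\end{theorem}

\begin{theorem}[KAM theorem, \cite{Pos}]\label{kam}
Let $\bar a>0$. There is an integer $r_0$ and, for each $\delta>0$, a number $\ep>0$ with the following property. Let $\omega_0\in\R^2$, and let $F$ be a $C^\infty$ function on $(\R^2/\Gamma)\times\{|y|\le1\}$ with $\|F\|_{C^{r_0}}<\ep$. Then for a set of Diophantine vectors $\omega$ of positive measure the Hamiltonian
\[
\omega_0\cdot y+y_1^2+\bar ay_2^2+F(x,y)
\]
has an invariant torus, given by a $C^\infty$ embedding that conjugates the flow to $\dot\theta=\omega$ and is $\delta$-close in $C^1$ to a map $\theta\mapsto(\theta,\mathrm{const})$.
\end{theorem}

Note that $\ep$ does not depend on $\omega_0$: the unperturbed Hamiltonian enters the smallness condition through its Hessian. The remaining facts are needed only from Section 7 on.

\begin{theorem}[\cite{DG}, \S\S3--4]\label{dg}
Let $Q=(-\Delta_g+V)^{1/2}>0$ act on a closed manifold, with eigenvalues $s_j$.

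(a) Suppose that the closed geodesics of length $T$ are primitive and non-degenerate, and that $\hat\varphi$ is smooth, has small support, and $\hat\varphi(0)=1$. Then, as $\rho\to\infty$,
\[
\sum_j\varphi(\rho-s_j)e^{-iTs_j}\to\frac T{2\pi}\sum_\gamma\epsilon_\gamma|\det(I-P_\gamma)|^{-1/2}.
\]
Here $\gamma$ runs over the oriented closed geodesics of length $T$, $P_\gamma$ is the linearised Poincar\'e map, and $\epsilon_\gamma$ is a power of $i$ determined by the Morse index.

(b) Suppose that the unit speed geodesic flow at time $T$ is the identity on an open conic set. If $B$ is a classical pseudo-differential operator of order $0$ with microsupport in this set, then $(e^{-4iTQ}-1)B$ has order $-1$.
\end{theorem}

The factor $4$ in (b) removes the Maslov factor from the principal symbol.

\begin{theorem}[\cite{KT,Ano}]\label{bumpy}
On a closed manifold, a primitive closed geodesic can be made non-degenerate by an arbitrarily small change of the metric that keeps it a geodesic. The metrics all of whose closed geodesics are non-degenerate are dense.
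\end{theorem}

\begin{theorem}[\cite{Gra}]\label{grayson}
Under the curve shortening flow, a smooth simple closed curve on a closed surface stays simple. It either shrinks to a point in finite time, or exists for all time and has curvature tending to zero in $C^\infty$.
\end{theorem}

A \emph{minimal line} is a complete geodesic in $(\R^2,g)$ that minimises length between any two of its points.

\begin{theorem}[Morse, Hedlund; see \cite{Ban}, \S6]\label{hedlund}
Each minimal line stays at bounded distance from a straight line, and so has a direction. Distinct minimal lines with the same irrational direction are disjoint. For each primitive $m\in\Gamma$ there are minimal lines invariant under translation by $m$, and such a periodic line meets no other minimal line of direction $m$. Every non-periodic minimal line of direction $m$ lies in a strip between two neighbouring periodic ones, and is asymptotic to one side in the past and to the other in the future. Distinct lines with the same asymptotes in the past and in the future are disjoint.
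\end{theorem}

\section{Main results. Reduction to a propagation estimate}

\begin{definition}
A metric on $\R^2$ is \emph{laminar} if
\begin{equation}\label{laminar}
g=dS^2+f^2d\psi^2,
\end{equation}
where $S$, $\psi$ and $f>0$ are smooth, and $dS$, $d\psi$, $f$ are periodic.
\end{definition}

The metric $dS^2+d\psi^2$ is periodic and therefore complete. Hence $(S,\psi)$ is a diffeomorphism of the plane, and it transforms $\Gamma$ into another lattice of translations. So laminar metrics are, up to a change of variables, the metrics $dx_1^2+f(x)^2dx_2^2$ with an arbitrary lattice and an arbitrary positive periodic $f$. Equivalently, the torus has a foliation by geodesics that is smoothly equivalent to a linear one; indeed, the one-form dual to a unit geodesic vector field on a surface is closed. All flat metrics are laminar. So are the metrics $(U_1(x_1)+U_2(x_2))|dx|^2$ with periodic $U_j>0$: take $dS=U_1^{1/2}dx_1+U_2^{1/2}dx_2$ and $d\psi=U_1^{-1/2}dx_1-U_2^{-1/2}dx_2$.

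\begin{theorem}\label{main}
Let $d=2$. The laminar metrics form an open set. If $g$ is laminar, then for all $A$, $V$ and $M$ we have, uniformly in $x$,
\begin{equation}\label{lds}
e(\lambda;x)=\frac1{4\pi}\Bigl(\lambda+\frac13K(x)-V(x)\Bigr)+O(\lambda^{-M}),\qquad\lambda\to\infty.
\end{equation}
\end{theorem}

Formula \eqref{ids} follows by integration and the Gauss--Bonnet theorem. We call a metric \emph{irregular} if, for $A=0$ and every $V$, the function $N(\lambda)$ cannot be written as $o(1)$ plus a finite linear combination of terms $\lambda^\alpha\ln^k\lambda$ with real $\alpha$.

\begin{theorem}\label{converse}
Let $d=2$. For an open and dense set of metrics $g$, either $g$ is irregular, or the torus $\R^2/\Gamma$ has a continuous foliation by geodesics.
\end{theorem}

\begin{theorem}\label{high}
Let $d\ge3$, and let $\Gamma$ be any lattice. Every neighbourhood of a flat metric contains a metric for which \eqref{jump} holds with $A=0$ and every $V$. It also contains a non-empty open set of irregular metrics.
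\end{theorem}

Openness in Theorem \ref{main} is a part of Lemma \ref{coords}. Formula \eqref{lds} rests on the following estimate.

\begin{lemma}\label{noreturn}
Let $g$ be laminar, $a\in C_c^\infty(T^*\R^2\setminus0)$ and $\zeta\in C_c^\infty(\R^2)$. There is $T_0$ such that, for every $M$,
\[
\sup_{T_0\le t\le h^{-M}}\|\zeta U(t)\Op(a)\|=O(h^\infty).
\]
\end{lemma}

Before using it, we record the corresponding classical fact. In the coordinates $(x_1,x_2)=(S,\psi)$ we have $p=\xi_1^2+f^{-2}\xi_2^2$. The set $\{\xi_2=0\}$ is invariant under the geodesic flow, so the sign of
\begin{equation}\label{q}
q(x,\xi):=\langle\xi,d\psi\rangle_g=f^{-2}\xi_2
\end{equation}
is conserved. Along a geodesic, $\psi$ is strictly monotone if $q\ne0$, and $S$ is strictly monotone if $q=0$. In particular, there are no geodesic loops in $\R^2$.

\begin{proof}[Proof of \eqref{lds}, given Lemma \ref{noreturn}]
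All estimates are uniform in $x\in\CO$. Write $\mu=\mu_x$ and $h=1/\rho$, and recall that $\mu(s)\ll s^2$. Take a real $\chi\in C_c^\infty((1/3,3))$ equal to $1$ on $[1/2,2]$. The function $v=\chi(h^2H)\delta_x$ has norm $O(h^{-1})$ and is $O(h^\infty)$ outside any fixed neighbourhood of $x$. Moreover, $v=\Op(a)v+O(h^\infty)$ for a suitable $a$ as in the lemma. Thus for any $t_0>0$ and $M$,
\begin{equation}\label{schr}
\langle U(t)v,v\rangle=O(h^\infty),\qquad t_0\le|t|\le h^{-M}.
\end{equation}
For $t\ge T_0$ this is the lemma. For $t_0\le t\le T_0$ it follows from Egorov's theorem and the absence of loops, and negative $t$ are covered by complex conjugation.

Let $\tilde\chi\in C_c^\infty((1/4,4))$ equal $1$ on $\supp\chi$. Fourier inversion gives
\[
\tilde\chi(E)e^{-it\sqrt E/h}=\int k(t,\tau)e^{-i\tau E/h}\,d\tau,
\]
where $k=O(h^{-1})$. Integration by parts shows that $k=O(h^{m-1}(|t|+|\tau|)^{-m})$ for every $m$ when $\tau/t\notin[1/8,2]$. So \eqref{schr} implies, again for any $t_0>0$ and $M$,
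\begin{equation}\label{wave}
w(t):=\int\chi(h^2s^2)^2e^{-its}\,d\mu(s)=O(h^\infty),\qquad t_0\le|t|\le h^{-M}.
\end{equation}

Put $T=\rho^M$. Choose $\varphi_0\ge0$ with $\varphi_0\ge1$ on $[-1,1]$ and $\hat\varphi_0\in C_c^\infty$. Since $w=O(\rho^2)$ for all $t$, \eqref{wave} shows that any interval $I\subset[3\rho/4,5\rho/4]$ of length $1/T$ satisfies
\[
\int_Id\mu\ll\frac1T\int|\hat\varphi_0(t/T)w(t)|\,dt\ll\frac{\rho^2}T.
\]
With $\varphi$ from Theorem \ref{short} and $\varphi_T(s)=T\varphi(Ts)$, it follows that
\[
\mu(\rho)-\varphi_T*\mu(\rho)=O(\rho^{2-M}).
\]
Next, $(\varphi_T-\varphi)*\mu=\Phi_T*d\mu$, where $\hat\Phi_T(t)=(\hat\varphi(t/T)-\hat\varphi(t))/(it)$. The function $\Phi_T$ decays rapidly, uniformly in $T\ge1$. So inserting the factor $\chi(h^2s^2)^2$ changes $\Phi_T*d\mu(\rho)$ by $O(\rho^{-\infty})$. The resulting integral equals $(2\pi)^{-1}\int\hat\Phi_T(t)e^{it\rho}w(t)\,dt$. It is $O(\rho^{-\infty})$ by \eqref{wave}, because $\hat\Phi_T$ vanishes in a fixed neighbourhood of $0$.

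We conclude that $\mu(\rho)=\varphi*\mu(\rho)+O(\rho^{-\infty})$. By Theorem \ref{short}, $e(\lambda;x)$ has a complete expansion in the powers $\lambda^{1-j/2}$, $j\ge0$, possibly with one term $\ln\lambda$. The coefficients are found as in \cite{KP,PS09}. In the heat kernel $t\int e^{-t\lambda}e(\lambda;x)\,d\lambda$, the term $\ln\lambda$ would produce $\ln t$, a term $\lambda^{-j}$ with integer $j\ge1$ would produce $t^j\ln t$, and a half-integer power of $\lambda$ would produce a half-integer power of $t$. None of these is present. Only the linear and the constant terms remain, and the first two heat coefficients give \eqref{lds}.
\end{proof}

\section{Non-resonant coordinates}

We call the coordinates $(x_1,x_2)=(S,\psi)$ in \eqref{laminar} \emph{non-resonant} if for each smooth periodic function $F$ there is a constant $c$ such that the equation
\begin{equation}\label{cohom}
\partial_1u=F-c
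\end{equation}
has a smooth periodic solution. Note that $\partial_1$ is the vector field $\nabla S$. The rescaling in the next proof is the one used in \cite{Bou} near Liouville tori.

\begin{lemma}\label{coords}
Let $g_0$ be laminar. Every metric $g$ close enough to $g_0$, including $g_0$, has three representations \eqref{laminar} with non-resonant coordinates $(S_j,\psi_j)$, such that the covectors $d\psi_1,d\psi_2,d\psi_3$ are pairwise linearly independent at every point.
\end{lemma}

\begin{proof}
We work in coordinates in which the symbol of $g_0$ is $p_0=\xi_1^2+a(x)\xi_2^2$. Suppose that the lines $x_2=\mathrm{const}$ are closed on the torus, and let $a_0(x_2)$ be the mean of $a$ along them. Replacing $x_2$ by $\int a_0^{-1/2}dx_2$ replaces $a$ by $a/a_0$. So in all cases we may assume that each non-zero frequency $\theta$ in the Fourier series of $a$ has $\theta_1\ne0$. Truncating this series, we write
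\[
a=\bar a+\partial_1u+a_1,
\]
where $\bar a>0$ is the mean of $a$, the function $u$ is a trigonometric polynomial, and $\|a_1\|_{C^{r_0}}$ is as small as we wish.

Substitute $\xi=(1,0)+\delta y$. Up to a constant change of time, the geodesic flow becomes the flow of
\[
\delta^{-2}(p_0-1)=2\delta^{-1}y_1+y_1^2+a(x)y_2^2.
\]
The time $\delta$ map of the Hamiltonian $\frac12u(x)y_2^2$ differs from the identity by $O(\delta)$, and transforms $y_1$ into $y_1-\frac\delta2(\partial_1u)y_2^2+O(\delta^2)$. After composition with this map, our Hamiltonian equals
\[
2\delta^{-1}y_1+y_1^2+\bar ay_2^2+a_1(x)y_2^2+O(\delta)
\]
in $C^{r_0}(\{|y|\le1\})$. We fix first $u$, then $\delta$, and then a neighbourhood of $g_0$, so that Theorem \ref{kam} applies to the symbol $p$ of every $g$ in this neighbourhood. We obtain three smooth invariant tori which are graphs over $\R^2/\Gamma$ and have pairwise non-parallel Diophantine frequency vectors $\omega_j$.

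On each torus $p$ is constant, since the orbits are dense. The torus is two-dimensional and tangent to the Hamiltonian vector field, so it is Lagrangian. After a dilation in $\xi$, it is the graph of a closed periodic form $dS_j$ with $|dS_j|_g=1$. A diffeomorphism of $\R^2/\Gamma$ homotopic to the identity takes $\nabla S_j$ to a constant multiple of $\omega_j$. Hence \eqref{cohom} can be solved by Fourier series. Let $d\psi_j$ be the pull-back of a non-zero constant form annihilating $\omega_j$. It is orthogonal to $dS_j$, which gives \eqref{laminar} with $f=|d\psi_j|_g^{-1}$.

If $d\psi_j$ and $d\psi_k$ are proportional at some point, then $\nabla S_j=\pm\nabla S_k$ there. The geodesic issuing in this direction has asymptotic direction parallel to both $\omega_j$ and $\omega_k$, so $j=k$.
\end{proof}

\section{An almost conserved quantity}

In this section we fix non-resonant coordinates $(x_1,x_2)$. Conjugation by $f^{1/2}$ takes $H$ to an operator in $L^2(\R^2,dx)$ in which $D_1$ occurs only through the term $(D_1-A_1)^2$. By \eqref{cohom}, there is a real function $\sigma$ with periodic differential and $\partial_1\sigma=A_1$. After a further conjugation by $e^{i\sigma}$ we have
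\[
H=D_1^2+L,
\]
where $L$ is a polynomial in $D_2$ with smooth periodic coefficients. Neither conjugation affects the supports of symbols.

Let $\mathcal A$ be the algebra of operators $b(x,D_2)$ whose symbols are periodic in $x$ and satisfy $|\partial_x^\alpha\partial_{\xi_2}^kb|\le C_{\alpha k}(1+|\xi_2|)^{m-k}$ for some $m$. Let $\mathcal I$ be the two-sided ideal of those for which this holds with every $m$. The elements of $\mathcal I$ are bounded in $L^2(\R^2)$. The map $b\mapsto b':=[D_1,b]$ is a derivation of $\mathcal A$ preserving $\mathcal I$. Fix a smooth function $\beta$ equal to $1$ on $(-\infty,-1]$ and to $0$ on $[1,\infty)$, and write $\beta$ also for $\beta(D_2)$. Since the derivative of this function has compact support,
\begin{equation}\label{ideal}
[b,\beta]\in\mathcal I\qquad\text{for all }b\in\mathcal A.
\end{equation}

\begin{lemma}\label{lax}
For each positive integer $M$ there is a finite sum
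\begin{equation}\label{P}
P=\beta H^M+\sum_{j\ge0}R_jD_1^j,\qquad R_j\in\mathcal I,
\end{equation}
such that $[H,P]\in\mathcal I$.
\end{lemma}

\begin{proof}
We work in the associative algebra of formal series $\sum_{n\le n_0}b_nD_1^n$, $b_n\in\mathcal A$, with the multiplication rule $D_1^nb=\sum_{j\ge0}\binom njb^{(j)}D_1^{n-j}$. Series without negative powers are actual operators, and for them this rule is the usual composition.

We look for series
\[
W=\sum_{n\ge0}W_nD_1^{-n},\quad W_0=1,\qquad C=\sum_{n\ge0}C_nD_1^{-n}
\]
with $HW=W(D_1^2+C)$. Here $W_n$ is to be a polynomial in $D_2$ with periodic coefficients, and $C_n$ a polynomial in $D_2$ with constant coefficients. Comparing the coefficients of $D_1^{-n}$, $n\ge0$, we get
\[
2W_{n+1}'=C_n+\sum_{j=1}^nW_jC_{n-j}-W_n''-LW_n.
\]
Applying \eqref{cohom} to the coefficient of each power of $D_2$, we find $C_n$ and $W_{n+1}$ recursively.

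The series $W$ is invertible. Since $\beta$ commutes with $D_1^2+C$, the series $B=W\beta W^{-1}$ commutes with $H$. By \eqref{ideal}, all coefficients of $B-\beta=[W,\beta]W^{-1}$ lie in $\mathcal I$. Split $(B-\beta)H^M=Y_++Y_-$ into its non-negative and negative powers of $D_1$, and put $P=\beta H^M+Y_+$. As $P+Y_-=BH^M$ commutes with $H$,
\[
[H,P]=-[H,Y_-].
\]
The left side has no negative powers of $D_1$, and the right side has no positive ones. So both equal $-2Y_{-1}'\in\mathcal I$, where $Y_{-1}$ is the coefficient of $D_1^{-1}$ in $Y_-$.
\end{proof}

\begin{lemma}\label{barrier}
Let $q$ be given by \eqref{q}. Let $a$ and $b$ be symbols with bounded support in $\xi$, supported in $\{q\ge c\}$ and $\{q\le-c\}$ respectively, where $c>0$. Then for every $M$ and all $t$,
\[
\|\Op(b)U(t)\Op(a)\|\ll h^{2M}(1+|t|).
\]
\end{lemma}

\begin{proof}
Modulo $O(h^\infty)$, the operators $\Op(a)$ and $\Op(b)$, and their products with differential operators, are localised at the frequencies $D_2\ge c'/h$ and $D_2\le-c'/h$ respectively. There $\beta$ equals $0$ and $1$. Moreover, an element of $\mathcal I$ stays bounded after multiplication on either side by any power of $D_2$. Hence the sum in \eqref{P} contributes $O(h^\infty)$ in both regions, and
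\[
P\Op(a)=O(h^\infty),\qquad\Op(b)(P-H^M)=O(h^\infty).
\]
Since $p$ is bounded away from zero on $\supp b$, there is a symbol $\tilde b$ supported in $\supp b$ with $\Op(b)=\Op(\tilde b)(h^2H)^M+O(h^\infty)$. Thus $\Op(b)=h^{2M}\Op(\tilde b)P+O(h^\infty)$. On the intersection of all Sobolev spaces, Duhamel's formula gives
\[
PU(t)=U(t)P+ih\int_0^tU(t-s)[H,P]U(s)\,ds.
\]
The commutator is bounded, and the lemma follows.
\end{proof}

\section{Propagation in a sector}

We now prove Lemma \ref{noreturn}. Let $q_j=\langle\xi,d\psi_j\rangle_g$ correspond to the three systems of coordinates of Lemma \ref{coords}. At a non-zero covector at most one $q_j$ vanishes. After a partition of unity, renumbering, and a change of signs of the $\psi_j$, we may assume that $q_1>0$ and $q_2>0$ on $\supp a$. Take $\chi\in C_c^\infty((0,\infty))$ equal to $1$ near $p(\supp a)$, and put
\[
\Sigma=\{q_1\ge0,\ q_2\ge0,\ p\in\supp\chi\},\qquad\phi=\psi_1+\psi_2.
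\]
The set $\Sigma$ is invariant under the geodesic flow and compact modulo $\Gamma$. The derivative of $\phi$ along the flow satisfies
\begin{equation}\label{speed}
\{p,\phi\}=2(q_1+q_2)\ge c>0\quad\text{on }\Sigma.
\end{equation}

Let $u(t)=U(t)\Op(a)v$ with $\|v\|\le1$. The estimates below are uniform in $v$ and in $0\le t\le h^{-M}$. If $b$ is a periodic symbol equal to $1$ near $\Sigma$, then
\begin{equation}\label{confined}
(1-\Op(b))u(t)=O(h^\infty).
\end{equation}
Indeed, $u(t)=\chi(h^2H)u(t)+O(h^\infty)$. Modulo $O(h^\infty)$, the operator $(1-\Op(b))\chi(h^2H)$ is a sum of two operators with symbols supported in $\{q_1\le-c'\}$ and $\{q_2\le-c'\}$, and Lemma \ref{barrier} applies to each of them.

Choose $R>\max_{\supp\zeta}\phi$ and a real $G\in C_c^\infty((R,R+1))$ with $\int G^2=1$. Put $F(s)=\int_s^\infty G^2$. The operator $X=ih[H,\phi]$ is a symmetric differential operator with periodic coefficients and semiclassical principal symbol $\{p,\phi\}$. Its quadratic form is
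\[
\langle Xw,w\rangle=2h\,\mathrm{Im}\int\bar w\,\langle(\nabla-iA)w,d\phi\rangle_g\,d\vol_g.
\]
Multiplying $w$ by a real function multiplies the imaginary part of the integrand by the square of this function. This gives the exact identity $ih[H,F(\phi)]=-G(\phi)XG(\phi)$, that is,
\begin{equation}\label{flux}
\frac d{dt}\langle F(\phi)u(t),u(t)\rangle=-\langle Xw,w\rangle,\qquad w=G(\phi)u(t).
\end{equation}

All derivatives of $G(\phi)$ are bounded, so \eqref{confined} holds for $w$ as well, and $\|Xw\|\ll1$. Choose $b$ in \eqref{confined} with $0\le b\le1$, with bounded support in $\xi$, and with $\{p,\phi\}\ge c/2$ on $\supp b$. The principal symbol of $\tilde X=X\Op(b)+1-\Op(b)$ has a positive lower bound. By G\aa rding's inequality, for small $h$,
\[
\langle Xw,w\rangle=\mathrm{Re}\,\langle\tilde Xw,w\rangle+O(h^\infty)\ge-O(h^\infty).
\]

By \eqref{speed}, there is $T_0$ such that all trajectories starting in $\supp a$ lie in $\{\phi>R+2\}$ at time $T_0$. Egorov's theorem gives $\langle F(\phi)u(T_0),u(T_0)\rangle=O(h^\infty)$. Integrating \eqref{flux}, we obtain the same bound for $T_0\le t\le h^{-M}$. Since $F\ge0$ and $F(\phi)=1$ on $\supp\zeta$, this proves Lemma \ref{noreturn}, and with it Theorem \ref{main}.

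\section{Contribution of closed geodesics}

Here $d\ge2$ and $A=0$. We are interested in geodesics that are closed in $\R^d$, that is, in contractible closed geodesics of the torus. The first lemma is the familiar clustering argument for periodic flows; compare \cite{DG,Wei}.

\begin{lemma}\label{cluster}
Suppose that the geodesics issuing from a non-empty open subset of $S^*\R^d$ are closed and have a common period $T$. Then \eqref{jump} holds.
\end{lemma}

\begin{proof}
Choose a non-zero $\zeta\in C_c^\infty(\R^d)$ and a closed ball $\Omega$ such that $\supp\zeta\times\Omega$ lies in the cone over this set. For $\xi\in\rho\Omega$ put $u_\xi=\zeta e^{ix\cdot\xi}$. Then $\|Qu_\xi\|\ll\rho$ and
\[
\|(e^{-4iTQ}-1)u_\xi\|^2=2\langle(1-\cos4TQ)u_\xi,u_\xi\rangle\ll\rho^{-2},
\]
because the middle expression can be computed on a large torus, where Theorem \ref{dg}(b) applies.

The measure $\mu(I)=\int_{\rho\Omega}\|\mathbf 1_I(Q)u_\xi\|^2d\xi$ has total mass $c\rho^d$. By Chebyshev's inequality, for a large constant $C$ half of its mass lies in
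\[
\{s:\ 1\le s\le C\rho,\ |e^{-4iTs}-1|\le C/\rho\}.
\]
This set consists of $O(\rho)$ intervals of length $O(1/\rho)$, so one of them, $I$, has $\mu(I)\gg\rho^{d-1}$. By Plancherel's theorem in $\xi$,
\[
\mu(I)\ll\|\mathbf 1_I(Q)\zeta\|_{\mathrm{HS}}^2\ll\int_{\sqrt\lambda\in I}dN(\lambda).
\]
Thus $N$ increases by at least $c'\rho^{d-1}$ on an interval of bounded length contained in $[1,C^2\rho^2]$. These intervals go to infinity with $\rho$, since $N$ is locally bounded. Dividing them into unit intervals gives \eqref{jump}.
\end{proof}

\begin{lemma}\label{isolated}
There is an open set $\mathcal U$ of irregular metrics whose closure contains every metric having a closed geodesic in $\R^d$.
\end{lemma}

\begin{proof}
Let $\mathcal U$ consist of the metrics that have closed geodesics in $\R^d$, the shortest of which is non-degenerate and unique up to orientation and translation by $\Gamma$. Closed geodesics of bounded length form a compact set modulo $\Gamma$, locally uniformly in the metric. By the implicit function theorem, $\mathcal U$ is open.

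Suppose that $g$ has a closed geodesic in $\R^d$. Since $\Gamma$ has no torsion, the underlying primitive closed geodesic of the torus is contractible. By Theorem \ref{bumpy}, we make it non-degenerate, so that it persists, and then make all closed geodesics non-degenerate. There are now finitely many shortest contractible ones. Multiply the metric by $1-t\zeta$, where $\zeta\ge0$ is a bump function at a point of one of them, supported away from the others. For small $t>0$ the continuation of this geodesic is strictly the shortest, so the new metric lies in $\mathcal U$.

Let $g\in\mathcal U$, and let $T$ be the shortest length. Take $\varphi$ as in Theorem \ref{dg}(a), and consider
\[
J(\rho)=\int_0^\infty\varphi(\rho-s)e^{-iTs}\,dN(s^2).
\]
Up to $O(\rho^{-\infty})$, it depends only on the kernel of $\cos tQ$ for $t$ near $T$. So it can be computed on a torus $\R^d/L\Gamma$ on which all closed geodesics of length at most $T+1$ are contractible. The translates of the shortest geodesic, with both orientations, have the same Morse index and the same $|\det(I-P_\gamma)|$. Hence $J(\rho)$ has a non-zero limit.

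On the other hand, a remainder $o(1)$ in $N$ contributes $o(1)$ to $J$, by one integration by parts. A term $\lambda^\alpha\ln^k\lambda$ contributes $O(\rho^{-\infty})$, because all moments of $\varphi(s)e^{iTs}$ vanish. So $g$ is irregular.
\end{proof}

\section{Planar metrics without closed geodesics}

Theorem \ref{converse} follows from Lemma \ref{isolated} and the next lemma, if we take for the open dense set the complement of the boundary of $\mathcal U$. The lemma is an analogue of the Birkhoff--Mather alternative for twist maps \cite{Mat}. The link between absence of closed geodesics and convex exhaustions goes back to \cite{Ban80}.

\begin{lemma}
If $(\R^2,g)$ has no closed geodesic, then $\R^2/\Gamma$ has a continuous foliation by geodesics.
\end{lemma}

\begin{proof}
Take periodic minimal lines in the directions of two generators of $\Gamma$. For large $R$, four of their translates bound a quadrilateral of perimeter $O(R)$ which contains a disc of radius $R$ and has interior angles less than $\pi$. Rounding the corners, we obtain a smooth simple closed curve with geodesic curvature $k\ge0$, $k\not\equiv0$, bounding a domain $\Omega$. Under the curve shortening flow $k_t=k_{ss}+k^3+Kk$, so $k$ becomes positive and the curve moves strictly inwards. It stays in $\overline\Omega$, which we may regard as a subset of a large torus. As there is no closed geodesic, Theorem \ref{grayson} shows that the curve shrinks to a point $o$. So $\Omega\setminus\{o\}$ is foliated by strictly convex closed curves.

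Let $\alpha$ be the one-form dual to the unit tangent field of these curves. Then $|d\alpha|=k$, and $\int_\Omega k\,d\vol_g=\iint k^2\,ds\,dt$ is the initial length, which is $O(R)$. The domain $\Omega$ contains at least $cR^{3/2}$ disjoint discs of radius $R^{1/4}$ centred at lattice points. One of them, $B_R$, avoids $o$ and satisfies
\[
\int_{B_R}|d\alpha|\,d\vol_g\ll R^{-1/2}.
\]
We translate its centre to the origin.

Fix a point $x$, and consider an arc of fixed length of the leaf through $x$, containing $x$. The leaf surrounds $o$ and therefore leaves $B_R$, so for large $R$ the arc is simple. The arc and a shortest geodesic between its ends both lie in $B_R$. By strict convexity of the leaves, each critical point of the arrival time of the flow along this geodesic is a strict maximum. So the geodesic meets the arc only at its ends. By Stokes' theorem applied to the domain between them, the length of the arc exceeds the distance between its ends by $O(R^{-1/2})$. Hence, along a subsequence, the leaves through $x$, parametrised by arc length, converge to a minimal line through $x$.

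We choose one subsequence for all $x$ in a countable dense set. Distinct limiting lines are disjoint. Otherwise they would cross transversally, the approximating leaves would meet and so coincide, and the limits would be equal. Taking the closure of this family, we get a family $\mathcal F$ of pairwise disjoint minimal lines covering the plane. They all have the same direction.

It remains to make $\mathcal F$ periodic, for which we use Theorem \ref{hedlund}. If the direction is irrational, $\mathcal F$ consists of all minimal lines with this direction, and so is $\Gamma$-invariant. Suppose that it is the direction of a primitive $m\in\Gamma$. Then all the periodic lines belong to $\mathcal F$. In a strip between neighbouring periodic lines, the leaves all have the same asymptotic behaviour, since otherwise they would cross. They cover the strip, so they include every minimal line with this behaviour. Thus $\mathcal F$ is invariant under translation by $m$. Complete $m$ to a basis $m,m'$ of $\Gamma$, keep the leaves between a periodic line and its translate by $m'$, and repeat them periodically. The tangent field of the resulting family is continuous, because distinct leaves are disjoint geodesics.
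\end{proof}

\section{Higher dimensions}

By Lemmas \ref{cluster} and \ref{isolated}, Theorem \ref{high} is a consequence of the following statement.

\begin{theorem}\label{zoll}
Let $d\ge3$. Every neighbourhood of a flat metric contains a periodic metric for which the geodesics issuing from some non-empty open subset of $S^*\R^d$ are closed and have a common period.
\end{theorem}

After a linear change of variables the flat metric is Euclidean. We choose orthogonal coordinates $(y,z)\in\R^{d-1}\times\R$ such that $\Gamma_0=\Gamma\cap\{z=0\}$ has rank $d-1$, and rescale so that $z(\Gamma)=10\Z$. A $\Gamma_0$-periodic perturbation supported in $\{|z|\le3\}$ then extends to a $\Gamma$-periodic one. Since $d\ge3$, we can choose a two-dimensional plane spanned by vectors of $\Gamma_0$. We identify it with $\C$ and put $\Lambda=\Gamma_0\cap\C$. Real linear maps of $\C$ are extended to $\R^d$ by the identity on the orthogonal complement.

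\subsection*{An isochronous layer}
Consider metrics of the form
\begin{equation}\label{layer}
\nu(z)\bigl(|dy|^2+b(z)^2dz^2\bigr)
\end{equation}
with even $\nu$ and $b$. Along a unit speed geodesic $E=\nu^2|\dot y|^2$ is conserved. If $E>0$, then $y$ moves along a straight line, and in terms of the Euclidean length $s$ on this line
\begin{equation}\label{ode}
b(z)^2\Bigl(\frac{dz}{ds}\Bigr)^2=\frac{\nu(z)-E}E.
\end{equation}
Fix a smooth even function $\sigma$ which equals $1$ on $[-1/2,1/2]$, is positive on $(-1,1)$ and vanishes elsewhere. Fix also a small $\ep\in(0,1/5)$. As in the classical construction of Zoll surfaces, we adjust the period by solving Abel's equation.

\begin{lemma}\label{iso}
For every large $\ell$ there are a metric $g_\ell$ of the form \eqref{layer}, Euclidean for $|z|\ge3$, and a number $E_\ell$ with the following properties.

(i) $g_\ell\to(1+\ep^2\sigma(z))(|dy|^2+dz^2)$ in $C^\infty$ as $\ell\to\infty$.

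(ii) If a geodesic meets $\{z=0\}$ and has $E$ close enough to $E_\ell$, then $z$ oscillates between two turning points in $(-2,2)$, with period exactly $2\ell$ in $s$.

(iii) For $E=E_\ell$ and $|z|\le1/2$ the slope $|dz/ds|$ is constant, and it tends to $\ep$ as $\ell\to\infty$.
\end{lemma}

\begin{proof}
Fix an even $w\in C_c^\infty((-3,3))$ with $w=1$ for $|z|\le1/2$, with $w\ge3/4$ for $|z|\le1$, and with $w=1-(|z|-1)^2$ for $1\le|z|\le5/2$. Put
\[
\tau=\pi/\ell,\qquad\nu=1+\ep^2\sigma+\tau^2w,\qquad E=1+\tau^2u,\quad0\le u\le1/2.
\]
The turning points are $\pm z_u$, where $z_u=1+\sqrt{1-u}$. By \eqref{ode}, half of the period equals
\begin{equation}\label{period}
\frac{2\sqrt E}\tau\int_0^{z_u}\frac{b(z)\,dz}{\sqrt{\ep^2\tau^{-2}\sigma(z)+w(z)-u}}.
\end{equation}
If $b=1$, the integral over $[1,z_u]$ is $\pi/2$. The integral over $[0,1]$, which we call $I_\tau(u)$, tends to $0$ in $C^\infty([0,1/2])$ by dominated convergence. Fix $\chi\in C_c^\infty((0,1/2))$ equal to $1$ near $1/4$, and define
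\[
f(u)=\chi(u)\Bigl(\frac\pi{2\sqrt{1+\tau^2u}}-\frac\pi2-I_\tau(u)\Bigr),\qquad
f_1(u)=-\frac1\pi\int_0^\infty\frac{f'(u+t)}{\sqrt t}\,dt.
\]
Then $f_1$ vanishes for $u\ge1/2$, tends to $0$ in $C^\infty$, and satisfies $\int_u^\infty f_1(t)(t-u)^{-1/2}dt=f(u)$. Put $b=1$ for $|z|\le1$ and $b=1+f_1(w(z))|w'(z)|$ for $1\le|z|\le2$, and cut off the correction smoothly in $2\le|z|\le5/2$. This adds $f(u)$ to the integral in \eqref{period}. So \eqref{period} equals $\pi/\tau=\ell$ for $u$ near $1/4$, and all three properties hold with $E_\ell=1+\tau^2/4$.
\end{proof}

We denote by $z=Z(s)$ the oscillation with $E=E_\ell$, $Z(0)=0$ and $Z'(0)>0$. Note that $Z(s)=Z(s')$ if and only if $s'\equiv s$ or $s'\equiv\ell-s$ modulo $2\ell$.

\subsection*{Rotating windows}
Fix $r\in(0,1)$ such that all non-zero vectors of $\Gamma_0$ are longer than $10r$. Let $\mathcal L$ be the layer $|z-2r\ep|\le r\ep/4$. Choose a smooth function $\vartheta(z)$ which is $0$ below $\mathcal L$, is $1$ above it, and is strictly increasing in it. For a large integer $n$ put
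\[
\kappa=e^{2\pi i/n},\qquad\Phi(y,z)=(e^{2\pi i\vartheta(z)/n}y,z).
\]
Horizontal rotations are isometries of $g_\ell$, so $\Phi_*g_\ell=g_\ell$ outside $\mathcal L$. Let $\chi(y)$ be a cut-off equal to $1$ for $|y|\le r$ and to $0$ for $|y|\ge2r$. We define $g'$ by adding to $g_\ell$ the tensor $\chi(y)(\Phi_*g_\ell-g_\ell)$ and all its translates by $\Gamma_0$. Then $g'-g_\ell\to0$ in $C^\infty$ as $n\to\infty$, uniformly in large $\ell$.

We call the set $\mathcal L\cap\{|y-m|<r\}$, $m\in\Gamma_0$, the \emph{window} at $m$. Inside the window at $0$ the geodesics of $g'$ are the images under $\Phi$ of those of $g_\ell$. So a geodesic that crosses $\mathcal L$ upwards inside a window emerges as the unperturbed geodesic rotated by $\kappa$ about the vertical axis of the window.

\subsection*{A closed geodesic}
Put $\delta=r/100$.

\begin{lemma}\label{polygon}
Let $n\ge3$. There are arbitrarily large $R$ for which the following holds after an arbitrarily small linear deformation of $\Gamma$ acting in $\C$. There are points $m_j\in2\Lambda$, $j\in\Z/n\Z$, with $|m_j-\kappa^jR|<\delta$, such that none of the vectors $\kappa^jv$, where
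\[
v=\frac{1-\kappa^{-1}}n\sum_{j=0}^{n-1}\kappa^{-j}m_j,
\]
is parallel to a non-zero vector of $\Lambda$.
\end{lemma}

\begin{proof}
Dirichlet's theorem on simultaneous approximation gives $R$ and the $m_j$. Apply the map $y\mapsto y+t\bar y$ with small $t\in\C$. It replaces $v$ by $v+tv'$. Since $\sum_j\kappa^{-2j}=0$, we have $|v'|\le|1-\kappa|\delta<|v|$. So for every non-zero $m\in\Lambda$ the holomorphic function $t\mapsto(m+t\bar m)/(v+tv')$ is not constant. It takes values in the lines $\kappa^j\R$ only on a set of measure zero, and almost every small $t$ will do.
\end{proof}

Undoing the deformation at the end changes the flat metric arbitrarily little, so we do not mention it again. We now put $\ell=|v|/2$, which tends to infinity with $R$. For $|y_0-R|<\delta$ define
\begin{equation}\label{rec}
y_{j+1}=m_j+\kappa(y_j-m_j)+\kappa^{j+1}v.
\end{equation}
Then
\[
\kappa^{-j-1}y_{j+1}-\kappa^{-j}y_j=v-(1-\kappa^{-1})\kappa^{-j}m_j.
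\]
These increments have sum zero over a period and modulus at most $4\pi\delta/n$. Hence $y_n=y_0$ and $|y_j-m_j|<15\delta$.

Consider a geodesic with $E=E_\ell$ and horizontal direction $\kappa^jv$ that approaches $\mathcal L$ from below, aimed at the point $(y_j,2r\ep)$. For large $\ell$, by Lemma \ref{iso}(iii), it crosses each half of $\mathcal L$ over a horizontal distance less than $r/3$. So it passes inside the window at $m_j$. It emerges as the geodesic of $g_\ell$ with direction $\kappa^{j+1}v$ through $(m_j+\kappa(y_j-m_j),2r\ep)$. By \eqref{rec}, after one period it is aimed at $(y_{j+1},2r\ep)$, provided that it is not disturbed when it crosses $\mathcal L$ downwards.

To check this, note that after half a period its horizontal position is within $15\delta$ of the lattice point $(m_j+m_{j+1})/2\in\Lambda$. The downward crossing of the level $2r\ep$ occurs a horizontal distance $4r+o(1)$ earlier. During the downward passage through $\mathcal L$ the horizontal distance from this lattice point is therefore between $3r$ and $5r$, and there $g'=g_\ell$. Since $\kappa^n=1$ and $y_n=y_0$, we have obtained a closed geodesic $\gamma$ of $g'$ in $\R^d$.

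\begin{lemma}\label{simple}
For almost every choice of $y_0$, the projection of $\gamma$ to $\R^d/\Gamma$ has no self-intersections.
\end{lemma}

\begin{proof}
Write $\gamma$ as $(Y(s),Z(s))$, $s\in\R/2n\ell\Z$, with $Y(s)\in\C$. A self-intersection is a pair $s\ne s'$ with $Z(s)=Z(s')$ and $Y(s)-Y(s')\in\Lambda$. The pairs with equal heights form finitely many one-parameter families. Adding $c$ to $y_0$ adds $e^{i\Theta(s)}c$ to $Y(s)$, where $\Theta(s)$ is the angle of rotation accumulated in the windows. So the pairs with $e^{i\Theta(s)}\ne e^{i\Theta(s')}$ exclude only a countable union of smooth curves in the $c$-plane.

The function $\Theta$ increases by $2\pi$ along $\gamma$, and it is strictly increasing inside the windows. Thus if $e^{i\Theta(s)}=e^{i\Theta(s')}$, the two points lie on the same arc between consecutive windows. Then $Y(s)-Y(s')$ is a non-zero real multiple of some $\kappa^jv$, and it does not belong to $\Lambda$ by Lemma \ref{polygon}.
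\end{proof}

\subsection*{Proof of Theorem \ref{zoll}}
By Lemma \ref{simple}, a thin tube around $\gamma$ is embedded in the torus. Undoing the rotations one after another, we identify it isometrically with a neighbourhood of the curve $\{y'=0,\ z=Z(s)\}$ in
\[
(\R/2n\ell\Z)_s\times\R^{d-2}_{y'}\times\R_z\quad\text{with the metric}\quad\nu(z)\bigl(ds^2+|dy'|^2+b(z)^2dz^2\bigr).
\]
The ends are glued without a twist because $\kappa^n=1$. For a large integer $J$ put $\varrho=Jn\ell/\pi$ and
\[
h_\varrho=\Bigl(1-\frac{|y'|^2}{\varrho^2}\Bigr)ds^2+|dy'|^2+\frac{(y'\cdot dy')^2}{\varrho^2-|y'|^2}.
\]
This is the metric of the round $(d-1)$-dimensional sphere of radius $\varrho$ near a great circle. Using a cut-off independent of $J$ and supported in the tube, we change $g'$ so that near $\gamma$ it equals
\[
\nu(z)\bigl(h_\varrho+b(z)^2dz^2\bigr).
\]
The change tends to zero in $C^\infty$ as $J\to\infty$.

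For the new metric the horizontal projection of a geodesic is a great circle, and $z$, as a function of the length along this circle, still satisfies \eqref{ode}. In particular, $\gamma$ is still a geodesic. Geodesics starting close enough to $\gamma$ stay, during $J$ turns, in the region where the cut-off equals $1$. After the horizontal distance $2\pi\varrho=2Jn\ell$ the great circle closes up, and by Lemma \ref{iso}(ii) the variable $z$ has made exactly $Jn$ oscillations. So all these geodesics are closed in the tube, and hence in $\R^d$. They form a smooth connected family of closed geodesics, so by the first variation formula they have the same length.

Finally, choosing $\ep$ small and then $n$, $R$ and $J$ large, in this order, we place the metric in any prescribed neighbourhood of the flat one. This proves Theorem \ref{zoll} and Theorem \ref{high}. \qed

\end{document}
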